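\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb, palatino}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb Z}
\def\PL{\textnormal{PL}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}

\begin{document}

\title{Amenable subgroups of $\PL^+(I)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every subgroup of $\PL^+(I)$ either is elementary amenable or contains
Thompson's group $F$. No assumption is made on slopes or breakpoints.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the amenable subgroups of $\PL^+(I)$, the group of
increasing piecewise linear homeomorphisms of $I=[0,1]$ with finitely many
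breakpoints. Our main result, Theorem~A in \S~\ref{main_section}, says that a
subgroup of $\PL^+(I)$ with no subgroup isomorphic to Thompson's group $F$ is
elementary amenable. This is the Brin--Sapir conjecture
(see \cite{Brin_EA,BBM}), in its general form, where slopes and breakpoints are
arbitrary real numbers.

Two familiar obstructions to amenability never occur in $\PL^+(I)$:
\begin{itemize}
\item There are no nonabelian free subgroups, by Brin--Squier \cite{Brin_Squier}.
\item Stable commutator length vanishes in every subgroup, by Calegari
\cite{Calegari}.
\end{itemize}
Calegari was motivated by the amenability problem for $F$, and by the conjecture
that the second property forces a finitely presented torsion free group to be
amenable. Fournier-Facio and Lodha \cite{FFL} disproved that conjecture with a
piecewise projective group, and OpenAI \cite{OpenAI} recently proved that $F$ is
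not amenable. Theorem~A shows that $F$ is the only obstruction in $\PL^+(I)$, and
that amenability and elementary amenability coincide there. Its proof does not
use \cite{OpenAI}.

The closest earlier result is Brin's ubiquity theorem \cite{Brin_ubiquity}, which
is our only source of copies of $F$. Solvable subgroups were described by Navas
\cite{Navas} and Bleak \cite{Bleak}. Elementary amenable subgroups are much more
complicated: Bleak, Brin and Moore \cite{BBM} found finitely generated ones whose
elementary classes are cofinal in the ordinal $\varepsilon_0$.

The proof is by contradiction. In \S~\ref{chain_section} we extract from a
counterexample a descending chain of finitely generated groups. In
\S~\ref{wandering_section} we show that one of them has a wandering interval. In
\S~\ref{orbit_section} we prove Theorem~B, which describes the orbit of a
wandering interval under an arbitrary finitely generated subgroup of $\PL^+(I)$
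by means of one expanding map. In \S~\ref{main_section} a compactness argument
shows that this map and the chain cannot coexist.

\section{Background material}\label{background_section}

\begin{definition}
The {\em elementary amenable} groups form the smallest class which contains the
finite and the abelian groups, and is closed under subgroups, quotients,
extensions and directed unions.
\end{definition}

\begin{definition}
Let $H<\PL^+(I)$. The {\em support} of $H$ is the set of points moved by some
element, and its components are the {\em orbitals} of $H$. A nonempty open
interval is {\em wandering} for $H$ if any two of its translates are equal or
disjoint. An element is {\em trivial} on a set if it fixes that set pointwise.
\end{definition}

A group can move a compact subset of one of its orbitals arbitrarily close to
either end. Each element of $[H,H]$ is trivial near every common fixed point of
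$H$. If $H$ is finitely generated, the breakpoints of its elements lie in
finitely many $H$-orbits.

\begin{theorem}[Brin]\label{Brin_theorem}
Let $J$ be an orbital of $H<\PL^+(I)$. If some element of $H$, restricted to $J$,
is trivial near one end of $J$ but not near the other, then $H$ contains a copy
of $F$.
\end{theorem}

See \cite{Brin_ubiquity}. The next theorem is needed only for
Corollary~\ref{amenable_corollary}.

\begin{theorem}[OpenAI]\label{OpenAI_theorem}
The group $F$ is not amenable.
\end{theorem}

See \cite{OpenAI}, or \cite{Kim_Lodha} for an exposition.

When a finite symmetric generating set $S$ is understood, $B_D$ denotes the set
of elements of word length at most $D$.

\section{Descending chains}\label{chain_section}

In this section and the next, $G$ is a subgroup of $\PL^+(I)$ which contains no
copy of $F$ and is not elementary amenable.

\begin{lemma}\label{chain_lemma}
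There are finitely generated subgroups $K_k<G$, orbitals $J_k=(a_k,b_k)$ of
$K_k$, and points $c_k$, for $k\ge1$, such that:
\begin{enumerate}
\item $K_{k+1}<[K_k,K_k]$, $\overline J_{k+1}\subset J_k$, $c_k<a_k<c_{k+1}$, and
$K_k$ is trivial on $[0,c_k]$;
\item for $m\ge k$ and $\epsilon>0$, some element of $K_k$ takes
$\overline J_{k+1}$ into $(a_m,a_m+\epsilon)$;
\item an element of $G$ which is trivial on some interval $(a_m,a_m+\epsilon)$
fixes $c_k$ for all $k\le m$.
\end{enumerate}
\end{lemma}
\begin{proof}
A group which is not elementary amenable has a finitely generated subgroup with
the same property, and so does its commutator subgroup. Hence there are
nontrivial finitely generated $K_k<G$ with $K_{k+1}<[K_k,K_k]$. The support of
$K_{k+1}$ has compact closure in that of $K_k$. So the infima $v_k$ of the
supports increase strictly to a point $y$ which lies in all the supports. Let
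$J_k=(a_k,b_k)$ be the orbital of $K_k$ containing $y$. After passing to a
subsequence, $v_k\le a_k<v_{k+1}$.

\step{1} Fix $K=K_k$. We claim that for some $m>k$ the orbit $Ka_m$ meets every
$J_n$.

Suppose not. Given $m$, choose $n$ with $Ka_m\cap J_n=\emptyset$. The component
of $I\setminus\overline{Ka_m}$ containing $J_n$ is wandering for $K$, and its
stabilizer contains $K_n$. The orbital of this stabilizer which contains $J_n$ is
also wandering. If we repeat this with some $m'>n$, the new interval has closure
in $J_n$, because $K_na_{m'}$ accumulates at both ends of $J_n$. We obtain
wandering intervals $Q_i$ with $\overline Q_{i+1}\subset Q_i$, each an orbital of
its stabilizer $H_i$ in $K$. After discarding finitely many, we may assume that
every orbit of breakpoints which meets $Q_1$ meets all the $Q_i$. Then no element
of $K$ has a breakpoint in $C_i=Q_1\setminus KQ_i$.

Let $g\in H_1$ be trivial near the left end of $Q_1$. Then $g$ is trivial near
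every point of $C_i$. For otherwise let $x$ be the first point of $C_i$ where
this fails. Since $x$ is not a breakpoint, $g$ is nontrivial just to the left of
$x$. So $x$ is not a limit of $C_i$ from the left, and is the right end of a
translate of $Q_i$. But $g$ is trivial near the left end of that translate,
contrary to Theorem~\ref{Brin_theorem}.

In particular $[H_1,H_1]<H_2$, so $H_2$ is normal in $H_1$ and preserves each
$H_1$-translate of $Q_2$. These accumulate at the left end of $Q_1$, so every
element of $H_2$ is trivial near that end. Therefore $H_2$ fixes $C_3$. This is
absurd, since the ends of $Q_3$ lie in $C_3\cap Q_2$. The claim follows.

Since $K_m$ moves $\overline J_{m+1}$ arbitrarily close to $a_m$, the group $K$
can move $\overline J_{m+1}$ into any $J_{n+1}$, and from there arbitrarily close
to $a_n$. So (2) holds after passing to a subsequence.

\step{2} Let $N$ be the group of elements of $G$ which are trivial on $J_{k+3}$.
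We claim that $N$ fixes a point $d_k\in[v_k,a_{k+1}]$. Choose $g\in K_k$ taking
$\overline J_{k+1}$ into $J_{k+3}$. The first fixed point $x$ of $g$ to the right
of $a_{k+1}$ lies in $J_{k+3}$. If the claim fails, $\langle N,g\rangle$ has an
orbital $(w,x)$ with $w<v_k$. Then $g$ is trivial near $w$ but not near $x$,
contrary to Theorem~\ref{Brin_theorem}.

The group $K_{k+2}$ fixes $d_k$. By (2), an element which is trivial on
$(a_m,a_m+\epsilon)$ for some $m\ge k+2$ is conjugate into $N$ by $K_{k+2}$, so
it fixes $d_k$ too. Now replace $K_k$ by $K_{3k}$, and put $c_k=d_{3k-2}$.
\end{proof}

\section{A wandering interval}\label{wandering_section}

\begin{lemma}\label{wandering_lemma}
The group $K_5$ has a wandering interval contained in $J_6$.
\end{lemma}
\begin{proof}
Write $K=K_5$, $J=J_6$ and $c=c_5$, and suppose the lemma is false. A $K$-orbit
which meets $J$ accumulates at both its ends, and is therefore dense in $J$. By
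Lemma~\ref{chain_lemma}, $K$ can move $\overline J$ into any nonempty open subset
of $J$. Since $K$ fixes $c$, it follows that
\begin{equation}\label{star}
\text{an element of $G$ which is trivial on a subinterval of $J$ fixes $c$.}
\end{equation}

\step{1} {\em Given an interval $U\subset J$ and $\delta>0$, only finitely many
affine maps of slope at least $\delta$ are restrictions to $U$ of elements of
$G$.}

Otherwise there are elements $g\in G$ which on a fixed smaller interval $U'$ are
affine, nontrivial, and arbitrarily close to the identity. By conjugating an
element of $K_7$, we find in any subinterval of $U'$ a component $[v,w]$ of the
closure of the support of some $f\in G$. Suppose $g$ is close to the identity,
$gv>v$ and $gw\ge w$. Then $\langle f,gfg^{-1}\rangle$ has an orbital $(v,e)$
with $gv<e\le gw$, and $gfg^{-1}$ is trivial near $v$ but not near $e$. This
contradicts Theorem~\ref{Brin_theorem}. The same applies to $g^{-1}$, so $g$ has
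a fixed point in $[v,w]$. Using two disjoint such intervals, we see that $g$ is
trivial on $U'$, a contradiction.

\step{2} Choose $t\in K_1$ taking $\overline J_2$ into $J$, and $\gamma\in K_3$
taking $\overline J_4$ into $J$. The points $\gamma^{-i}c$, $i\ge0$, are
distinct. They lie in $[c_3,c]$, which is a compact subset of an orbital $O$ of
$\langle t\rangle$. Let $p\in J$ be a fixed point of $t$, and let $U_\pm\subset J$
be one-sided neighborhoods of $p$ on which $t$ and $t^{-1}$ are affine. By
\eqref{star}, one of these two maps contracts $U_\pm$; call it $\tau_\pm$.

Put $p_i=\gamma^ip\in J$, and refer to $i$ as a {\em color}. Let $r_i>0$ be so
small that $V_i=[p_i-r_i,p_i+r_i]$ lies in $J$ and $\gamma^{-i}$ maps its halves
affinely into $U_\pm$. If $r\le r_i$ and $\kappa\in K$ is affine on
$[p_i-r,p_i+r]$, we call the image a {\em patch} of color $i$ with center
$\kappa p_i$. {\em Half-patches} are defined in the same way with one-sided
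intervals. Fix a finite symmetric generating set of $K$. Let $L>1$ bound the
slopes of the generators, and let $N$ be the total number of their breakpoints.

We claim that one can choose $3N+1$ colors, and their $r_i$, so that
\begin{equation}\label{dagger}
\parbox{.8\textwidth}{no interval $A$ lies in half-patches of two different
colors, and in the $L|A|$-neighborhoods of both their centers.}
\end{equation}
Suppose $A$ violates this, for colors $i,j$ and elements $\kappa,\kappa'$. Pull
$A$ back by $\kappa\gamma^i$, and expand it by the largest power $\tau^{-a}$
which keeps it in the appropriate $U_\pm$. The length of the result is bounded
below in terms of $L$, $t$ and $U_\pm$. Do the same for $j$, obtaining a power
$\tau'^{-b}$. By Step~1, the element
$$f=\tau'^{-b}\gamma^{-j}\kappa'^{-1}\kappa\gamma^i\tau^a$$
agrees on a subinterval of $(\kappa\gamma^i\tau^a)^{-1}A$ with a member $f_0$ of
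a finite symmetric subset of $G$ which is independent of $i,j$. Applying
\eqref{star} to the conjugate of $f_0^{-1}f$ by $\gamma^i\tau^a$ gives
$$f_0\,\tau^{-a}\gamma^{-i}c=\tau'^{-b}\gamma^{-j}c.$$
Call $i$ and $j$ {\em linked} if this equation has solutions with $\min(a,b)$
arbitrarily large. In that case $\tau=\tau'$, and $f_0$ fixes an end of $O$, near
which it commutes with $t$. So the $t$-orbit of $\gamma^{-j}c$ is determined by
$i$, $f_0$ and that end. Hence each color is linked to only finitely many. Choose
pairwise unlinked colors. Since $a,b\to\infty$ as $r_i,r_j\to0$, the claim
follows.

By \eqref{dagger} the chosen points $p_i$ lie in distinct $K$-orbits. Keep $2N+1$
of them whose orbits contain no breakpoint of a generator.

\step{3} Call a word in the generators {\em admissible} for $i$ if each of the
partial products, starting from the identity, maps an interval centered at $p_i$
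affinely onto a patch of radius $\epsilon$. Admissible words have only finitely
many germs at $p_i$. Indeed, after rescaling as in Step~2, the maps
$\kappa\gamma^i\tau_+^a$ have finitely many right germs at $p$; by \eqref{star}
such a germ determines $\tau_+^{-a}\gamma^{-i}c$, and hence $a$. Let $Y$ be the
finite set of images of the $p_i$ under admissible words, each with its color. By
density, we can take $\epsilon$ so small that each half of each $V_i$ contains
points of $Y$ of every color.

Choose a color $i$ which is not the color of the nearest point of $Y$ on either
side of any breakpoint. For $z\in Y$ of color $i$, let $d(z)$ be the distance
from $z$ to the nearest point of another color. Suppose that an admissible word
$\kappa$ exhibits $z$ as the center of a patch of radius $d(z)$. This holds for
$z=p_i$. Let $x$ be a nearest point of another color $j$, chosen to have the
shortest admissible word. By \eqref{dagger}, $x$ is not the center of a patch of
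radius $d(z)/L$. Therefore $d(z)>L\epsilon$. Also $x\ne p_j$, since otherwise $z$
would lie in $V_j$.

Let $s$ be the generator which undoes the last letter of the word for $x$. By the
choice of $i$, it is affine on $[z-d(z),z+d(z)]$. The image is a patch of radius
$|sz-sx|\ge\epsilon$. So $s\kappa$ is admissible, $d(sz)\le|sz-sx|$, and we may
repeat the construction with $sz$, forever. The quantity $d(z)/\kappa'(p_i)$
never increases, and takes finitely many values. Once it is constant, the word
for $x$ gets shorter at each step. This is a contradiction.
\end{proof}

\section{Orbits of wandering intervals}\label{orbit_section}

In this section $K$ is any subgroup of $\PL^+(I)$ with a finite symmetric
generating set $S$, and $X$ is the orbit of a wandering interval. Let $\Lambda$
be the set of points at which members of $X$ accumulate from the left. We write
$g\approx_y g'$ if $g$ and $g'$ agree on some interval $(y-\epsilon,y)$.

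\begin{thmB}
There are a constant $C$, a finite set $P\subset I$, and maps
$\omega:\Lambda\to B_C$ and $p:\Lambda\to P$ with $p(y)<y$, having the following
properties. Put $Ey=\omega(y)y$ and $e_n(y)=\omega(E^{n-1}y)\cdots\omega(y)$.
\begin{enumerate}
\item For each $W\in X$ there is $n(W)$ such that if $W\subset(x,y)$ and
$n\ge n(W)$, then $e_n(y)x\le p(E^ny)$.
\item If $y$ is not eventually periodic under $E$, then for each $g\in K$ there
are $a,b$ with $e_a(gy)g\approx_y e_b(y)$.
\item Let $g_0=1$ and $g_{i+1}\in Sg_i$. Then either each $e_n(y)$ has the same
left germ at $y$ as an element of some $B_Cg_i$, or there are $n_i$ such that the
elements $e_{n_i}(g_iy)g_i$ have only finitely many left germs at $y$.
\end{enumerate}
\end{thmB}

\subsection{Bands}

Order $X$ from left to right, and define the {\em height} of $x\in X$ to be
$h(x)=1-\log|x|$. Adjoin a least and a greatest element, of height $0$ and fixed
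by $K$. Only finitely many elements lie below any given height. An
{\em interval} of $X$ is a set $(l,r)$ with $l,r\in X$.

The {\em shift} of $g\in K$ at $x$ is $h(gx)-h(x)$. We say $g$ is {\em flat} on a
convex subset of $X$ if its shift is constant there. Finitely many such sets
cover $X$. If two elements are flat on a convex set and agree at one of its
points, they agree on all of it, because the level sets of $h$ are finite.

A {\em cut} is a division of $X$ into a lower part with no maximum and an upper
part with no minimum; it has two {\em sides}. An element which fixes a cut acts
near each side by a homothety. Two such nontrivial homotheties have a common
nontrivial power, since otherwise suitable products of them would move a member
of $X$ by an arbitrarily small nonzero amount.

\begin{definition}
A {\em band} is the restriction of an element of $K$ to an interval of $X$, which
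is either flat, or flat with different shifts on the two sides of one cut, called
its {\em break}. A {\em loop} is a band which fixes its break. A {\em system} is
a finite set of bands closed under inversion. Its {\em graph} has vertex set $X$,
and an edge from $x$ to $sx$ whenever the band $s$ moves $x$; inverse bands give
the same edge. A {\em word} is a composition of bands. A side is {\em periodic}
if some word fixes it with nontrivial germ.
\end{definition}

\begin{lemma}\label{forest_lemma}
There is a system whose graph is a forest with finitely many components, such
that each $s\in S$ satisfies the following.
\begin{enumerate}
\item[(a)] Any interval on which $s$ is flat is, up to a finite set, a finite
union of intervals on each of which $s$ is a word that meets no break.
\item[(b)] At each side of each cut, either the germ of $s$ is that of a word, or
both this side and its image are periodic.
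\end{enumerate}
\end{lemma}
\begin{proof}
Cutting the generators at finitely many elements gives a system with finitely
many components. We modify it several times. Each modification keeps the number
of components finite, and the old bands satisfy (a) and (b) with respect to the
new system. These conditions pass through successive modifications; for (b),
consider the first and last letters of a word which cannot be rewritten.

\step{1} Call two cuts equivalent if a word takes one to the other without using
any band at its break. Let $\Gamma$ be the graph whose vertices are the
equivalence classes, with an edge from $\xi$ to $g\xi$ for each band $g$ with
break $\xi$. A {\em left source} is either a loop which is nontrivial on the left
of its break, or a class in which a word using no break fixes a cut with nonzero
shift. Define {\em right sources} likewise. A class which is a source is a source
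on both sides. We arrange that
\begin{equation}\label{normal}
\parbox{.8\textwidth}{each edge of $\Gamma$ either comes from a loop or is a
bridge, and each component has at most one left and one right source.}
\end{equation}

Suppose the edge of $g$ is not a bridge. Then a word $w$ takes $\xi$ to $g\xi$
without using this edge. On a small interval around $\xi$, replace $g$ by
$w^{-1}g$, which is a loop or is flat.

Now assume the first half of \eqref{normal}, and suppose that a component has,
say, two left sources. Then there is a band $g$ with break $\xi$ such that on
each side of $\xi$, either $g$ is trivial, or some nontrivial germ $u$ fixing
$\xi$ and its conjugate $u'=gug^{-1}$ are both words avoiding the edge of $g$.
Indeed, if both sources are classes, take a bridge between them and pass to
common powers. If just one is a loop, take that loop. If both are loops, take one
which is trivial on the right if there is one, and either one otherwise. We may
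assume that $u$ moves points away from $\xi$. Remove a very small interval around
$\xi$ from the domain of $g$. The formula $g=u'^{-n}gu^n$ expresses each lost
edge by the remaining bands, with $n$ bounded away from $\xi$. So this
modification is allowed.

Each of these moves reduces the number of breaks, or the number of breaks not
belonging to loops. Thus we reach \eqref{normal}.

\step{2} We show that each edge of a band which is close enough to its break is a
bridge in the graph of the system.

Consider an embedded cycle through $x$, and let $A$ be the largest convex set
containing $x$ on which the word spelled by the cycle is defined and meets no
break. This word spells an embedded cycle at every point of $A$. No end of $A$ is
caused by a break. For otherwise the word gives a closed path in $\Gamma$ which
uses an edge, and has trivial germ on, say, the left side. If it crosses a
bridge, then one side of that bridge contains no left source. An excursion into
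that side has shift zero, so the cycle traverses an edge twice. If it crosses no
bridge, it uses a loop which is the only left source, with total exponent zero.
Again it traverses an edge twice.

Hence $A=(l,r)$, and each of $l,r$ is an end of the band in use at some step of
the cycle. At all other steps it has the same shift as $A$. Let $H$ bound the
heights of the ends of the bands. It follows that $h(l),h(r)\le h(x)+H$. Moreover
some image of $A$ along the cycle belongs to the finite set $M$ of intervals with
both ends of height at most $H$. To see this, take a step at which $l$ is an end
and a subsequent one at which $r$ is an end, with no such step between them. The
difference $h(l)-h(r)$ is constant in between, so both heights are at most $H$ at
the start or at the finish.

Form the locally finite graph whose vertices are the nonempty intervals, with an
edge from $A$ to $sA$ when the band $s$ is flat and nontrivial on $A$. Embedded
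cycles in this graph correspond to flat families of embedded cycles in $X$. Given
an edge $(x,sx)$ which is not a bridge, choose a cycle through it with $A$
maximal. This is possible by the bound on $h(l),h(r)$. Then the edge $(A,sA)$
lies on a cycle, but on no cycle avoiding $M$, since that would give a larger
$A$. There are only finitely many such edges: each one meets $M$, or lies on
every path outside $M$ between some two neighbors of $M$ which are joined outside
$M$. So the edges of $s$ which are not bridges lie in finitely many intervals not
containing its break.

\step{3} Cut the bands so that all edges of the bands with breaks are bridges. It
remains to replace the graph of the flat bands by a forest.

Give the elements of $X$, other than the two extremes, binary addresses as
follows. The leftmost element of least height has the empty address, and the
parts to its left and right are treated recursively. Let $Q(x)$ be the interval
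of elements whose addresses begin with that of $x$. If $s$ is flat, and $x,sx$
are higher than all ends of bands, then $s$ maps $Q(x)$ onto $Q(sx)$ by replacing
the prefix. So, up to finitely many edges, the flat bands amount to finitely many
rules $Q(u)\to Q(v)$, which we orient so that $u>v$ in the shortlex order.

If there are two rules $u\to v$ and $uw\to v'$, replace the second by the rule
between $vw$ and $v'$, discarding it if $vw=v'$. This process terminates, because
it lowers a left side. At the end each vertex has at most one flat edge to a
smaller vertex, so these edges form a forest.
\end{proof}

\subsection{Walks}

Fix such a forest. Let $R$ be a finite set of {\em roots} which contains the ends
of all bands and meets each component in a nonempty connected set. For
$x\notin R$, let $\omega(x)$ be the band along the first edge from $x$ towards
$R$, and call $Ex=\omega(x)x$ the {\em parent} of $x$. If a band $s\ne\omega(x)$
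moves $x$, then $sx$ is a child of $x$. We count an element among its own
ancestors and descendants. A {\em run} is a maximal convex subset of
$X\setminus R$ on which $\omega$ is constant. Our aim is to show that there are
finitely many runs.

Let $H=\max_Rh$. For $n\ge H$, let $X_n$ be the finite set of elements all of
whose ancestors have height at most $n$. Fix a direction, left or right. The
{\em guide} $z^*$ of $z\in X_n\setminus R$ is the first element of $X_n$ beyond
$z$ which is a root or has $\omega(z^*)\ne\omega(z)$. If $z^*$ is not a root,
then $s=\omega(z^*)$ is defined at $z$, since no root lies between them. If $sz$
is different from $z$ and has height at most $n$, we call it the {\em successor}
of $z$. A {\em walk} is a sequence $z_0,z_1,\dots$ of successors, with
$z_{i+1}=s_iz_i$.

If $sz=z$, then $s$ is a {\em one-sided loop}, meaning that it is trivial on one
side of its break. That break lies between $z$ and $z^*$, and we say that the
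walk is {\em blocked} at it. Let $V$ be the sum, over all bands, of the sizes of
the jumps of the shift.

\begin{lemma}\label{walk_lemma}
Walks have the following properties.
\begin{enumerate}
\item If the successors of $z$ and $z'$ have the same guide, so do $z$ and $z'$.
\item $[z_{i+1},z_{i+1}^*]\subset s_i[z_i,z_i^*]$. As long as the guides are
distinct, the variations of the shifts of the $s_i$ on $[z_i,z_i^*]$ add up to at
most $V$.
\item If $h(z_0^*)>h(z_0)+V+H$, then either the walk is blocked before a guide
repeats, or it {\em returns}: the first repetition is $z_t^*=z_0^*$, and
$h(z_t)\le h(z_0)+V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Say the direction is to the right. In (1), the two successors have the same value
of $\omega$, so both steps use the same band $s$. If $z<z^*\le z'$, then the
guide of $sz$ is at most $sz^*\le sz'$, which is impossible.

The inclusion in (2) holds because $s_iz_i^*$ is a root or has
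$\omega\ne s_i^{-1}$. Segments $[z,z^*]$ with distinct guides have no cut in
common, so each jump is counted at most once.

If $s_i^{-1}z_{i+1}^*\ne z_i^*$, then this element lies strictly between $z_i$
and $z_i^*$ and has $\omega=s_i$. So it is not in $X_n$, although its parent is,
and its height exceeds $n$. In either case its height is at least $h(z_i^*)$.
Hence $h(z_i^*)-h(z_i)$ decreases in total by at most the sum in (2), and stays
greater than $H$. Thus no guide is a root, and
$h(s_iz_i)\le h(s_iz_i^*)\le n$. Now (3) follows from (1).
\end{proof}

The next lemma disposes of one-sided loops.

\begin{lemma}\label{loop_lemma}
Let $\ell$ be a one-sided loop which moves points towards its break $\xi$. Then
$\omega(x)=\ell^{-1}$ for all $x$ moved by $\ell$ and close enough to $\xi$.
\end{lemma}
\begin{proof}
We treat all such loops at once. For each, choose $x_0$ moved by $\ell$, put
$x_j=\ell^jx_0$, and let $\lambda>0$ be the shift. The {\em tail} $T$ consists of
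$x_0$ and the elements between it and $\xi$. Take the tails so short that they
are disjoint and contain no root, and that no tail, and no image of a tail under
a band, contains a break. An element $x$ between $x_j$ (inclusive) and $x_{j+1}$
has {\em index} $j$ and {\em excess} $h(x)-h(x_j)$. The excess is bounded below.
The elements of excess at most $A$ lie on finitely many $\ell$-orbits. These are
rays in the forest, so $\omega=\ell^{-1}$ at all but finitely many of their
points.

A {\em seed} is an element $sx_j$ with $j\ge j_0$, where $s\ne\ell^{\pm1}$ is a
band which moves $T$. We walk from it in the direction of $s\xi$. Below, $C$
denotes constants independent of $A$, $j_0$ and $n$. Fix $A$ large compared to
these, and then $j_0$ so large that:
\begin{itemize}
\item[(i)] an element of a tail with index at least $j_0$ and
$\omega\ne\ell^{-1}$ has excess greater than $A$;
\item[(ii)] every descendant of a seed has height greater than $A$, and has
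excess greater than $A$ if it lies in a tail.
\end{itemize}
Let $n$ be large. Call the seed $z=sx_j$ {\em good} if it is in $X_n$, and its
walk is blocked, before a guide repeats, at a break whose pullback along the walk
lies strictly between $z$ and $s\xi$.

\step{1} Let $z_0$ be a seed whose walk has distinct guides before time $t\ge1$,
and suppose that $z_t$ has the same direction and guide as a seed $z'=s'x'_j$.
Let $U$ be an initial segment of $[z_t,z_t^*]$ whose pullback has heights at
least $h(z_0)-C$. {\em Then $z'\notin U$. Moreover, if $z_t$ lies between $z'$
and $s'\xi'$, then $h(z_t)\ge h(z')+A-C$.}

Indeed $\omega(z_t)=s'^{-1}$, so $s'^{-1}z_t=z_{t-1}$ is a descendant of a seed.
The second statement follows from (ii). By Lemma~\ref{walk_lemma}(2), heights on
$U$ are at least $h(z_t)-C$. If $z'\in U$, then $z_{t-1}$ either lies in $T'$ and
has excess at most $C$, or lies beyond $x'_0$ and has height at most $C$. Both
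contradict (ii).

\step{2} {\em The walk from a seed $z=sx_j\in X_n$ is blocked in each of the
following cases:
\begin{itemize}
\item[($\alpha$)] $z^*\in sT$;
\item[($\beta$)] $z^*$ is the first element of $X_n$ beyond $s\xi$, and all
elements from $s\xi$ up to $z^*$ have height greater than $h(z)+V+H$.
\end{itemize}
In case $(\alpha)$ the seed is good.}

Lemma~\ref{walk_lemma}(3) applies; in case ($\alpha$) this follows from (i),
because $\omega(s^{-1}z^*)=s$. If the walk returned at time $t$, Step~1 with
$z'=z$ would put $z_t$ between $z$ and $s\xi$, and give $h(z_t)>h(z)+V$. So it is
blocked.

\step{3} Suppose that some good seed is blocked at $\xi$, and let $d(\xi)\le n$
be the greatest final height of such a walk. {\em Then there is a band $s$ such
that $sx_j$ is good whenever $j\ge j_0$ and $h(x_j)\le d(\xi)-C_1$}, where $C_1$
is a constant.

Let $z_0,\dots,z_t$ attain $d=d(\xi)$, with $z_0\in s'T'$. Here $t\ge1$, as
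$s'T'$ contains no break. Let $\eta_i$ be the pullback of $\xi$ to time $i$.
Since $z_0$ is good, heights between $z_i$ and $\eta_i$ are at least $h(z_i)-C$.
Put $s=\omega(z_t)=s_{t-1}^{-1}$, which moves points on both sides of $\xi$, and
let $u=sx_j$. For large $C_1$ we have $u\in X_n$. The element $z_{t-1}$, and all
elements of $X_n$ between it and $\eta_{t-1}=s\xi$, have $\omega\ne s^{-1}$. So
$u$ satisfies ($\alpha$) or ($\beta$), and its walk is blocked.

Suppose that $u$ is not good. Then the image of $\xi$ lies between each term of
its walk and the guide of that term. We claim that this walk begins
$u=u_{t-1},u_{t-2},\dots,u_0$, with $u_{i-1}=s_{i-1}^{-1}u_i$. Indeed
$\omega(u_i)=s_i\ne\omega(z_i)$. So the guide of $u_i$ lies between $\eta_i$ and
$z_i$, inclusive, and has $\omega=\omega(z_i)=s_{i-1}^{-1}$. This band moves all
of $[z_i,z_i^*]$. It could therefore block $u_i$ only at a break strictly between
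$u_i$ and $\eta_i$, which would make $u$ good. This proves the claim.

Apply Lemma~\ref{walk_lemma}(2) to both walks. The shift of
$w=s_{t-1}\cdots s_0$ is within $C$ of $d-h(z_0)$ everywhere between $z_0$ and
$u_0$. Thus $h(u_0)\le h(z_0)-C_1+C$, and for large $C_1$ this forces $u_0$ to
lie beyond $s'\xi'$. Let $a$ be the first seed of $s'T'$ beyond $\eta_0$; it lies
between $\eta_0$ and $u_0$. Heights between $\eta_0$ and $a$ are at least
$h(a)-C$. So $wa\in T$, and heights between $\xi$ and $wa$ are at least
$h(wa)-C$. Hence $wa$ has excess at most $C$. But $w$ is a reduced word, each of
whose letters moves the current image of $a$, and $s_0\ne\omega(a)$. So $wa$ is a
descendant of $a$, contrary to (ii).

\step{4} Put two good seeds in the same {\em class} if they are blocked at the
same break after the same number of steps. By Lemma~\ref{walk_lemma}(1) they have
the same guides, and so lie in the same $sT$. The final heights of a class of $m$
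seeds therefore spread over a range of at least $(m-1)\lambda-V$.

Suppose $z_0$ and $z'$ are good seeds blocked at $\xi$ after $t>t'$ steps
respectively. Then $z_{t-t'}$ has the same guide as $z'$. Apply Step~1, with $U$
running up to the pullback of $\xi$. It shows that $z_{t-t'}$ lies between $z'$
and this pullback, and that the final height of $z_0$ exceeds that of $z'$ by at
least $A-C$. All final heights exceed $A$. As $A$ is large, we get
$$d(\xi)\ge\sum(m\lambda+1),$$
summed over the classes blocked at $\xi$, where $\lambda$ refers to the tail in
which the class starts. Now sum over $\xi$. By Step~3, the total of the terms
$m\lambda$ is at least $\sum_\xi\bigl(d(\xi)-C_1-h(x_{j_0})\bigr)$. Hence the
number of classes is bounded independently of $n$.

If the lemma fails, there are a band $s\ne\ell^{\pm1}$ and elements $x\in T$
arbitrarily close to $\xi$ with $\omega(x)=s$; if $\omega(x)=\ell$, pass to an
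ancestor. For large $n$, arbitrarily many seeds $sx_j$ then satisfy ($\alpha$)
and have distinct guides. They lie in distinct classes, which is a contradiction.
\end{proof}

\begin{lemma}\label{run_lemma}
There are only finitely many runs. The image of a run under $E$ is a union of
runs and roots.
\end{lemma}
\begin{proof}
By Lemma~\ref{loop_lemma}, we may shorten the tails so that $\omega=\ell^{-1}$ on
them. Remove each $x_0$ from its tail, and add its ancestors to $R$. Let $X'$ be
the set of elements with no ancestor in a tail. It is the forest of a system
whose bands end at roots, and in which no walk is blocked. Every other element
lies in the image $wT$ of a tail under a reduced word, with $wx_0\in X'$. The set
$wT$ is convex and adjacent to $wx_0$, the function $\omega$ is constant on it,
and $wx_0$ is a root or has the same value of $\omega$. So it suffices to count
the runs of $X'$.

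Fix a direction, and suppose that the run of $z$ is not immediately followed by
an element. Then $h(z^*)\to\infty$ with $n$, so for large $n$ the walk from $z$
returns. It does so in a number of steps bounded in terms of $z$ alone, because
$z_t$ is a descendant of generation $t$ and of height at most $h(z)+V$.

Define the {\em stretch} of a guide to be the smallest convex set containing it
and all the elements it guides. Some stretch on the cycle of guides of $z$
contains a break. Otherwise the proof of Lemma~\ref{walk_lemma} gives
$h(z_t)\le h(z)$, the walk goes round this cycle forever, and there are
infinitely many elements of bounded height. Distinct cycles have no guide in
common, and distinct stretches have no cut in common. So the number of these
cycles is bounded independently of $n$. But any finitely many runs have distinct
guides for large $n$, and the cycle of each has bounded length. Hence there are
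only finitely many runs of this kind.

It remains to count pairs $x<x'$ of consecutive elements in different runs.
Applying $\omega(x')$ gives another such pair, or a consecutive pair containing a
root, and the second outcome occurs eventually. The inverse operation replaces
the left element by its parent, so it too can be repeated only finitely often.
Thus there are finitely many such pairs.

Finally, consider a run on which $\omega=s$. Its image contains no element with
$\omega=s^{-1}$. Next to each end of the image there are roots or elements with
$\omega=s^{-1}$, unless that end is the break of the one-sided loop $s$, which is
itself the end of a run. This proves the last statement.
\end{proof}

\subsection{Integer heights}

By Lemma~\ref{run_lemma}, $E$ acts on sides. The germ of a word $w$ at a side
satisfies $E^aw=E^b$ for some $a,b$ bounded by the length of $w$. So periodic
sides are eventually periodic under $E$.

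Call a side {\em exceptional} for $s\in S$ if the germ of $s$ there is not that
of a word. By Lemma~\ref{forest_lemma} there are finitely many exceptional sides,
and near each of them $u's=su$, where $u$ and $u'$ are words which fix the side
and its image respectively and move points away from them. Choose a fundamental
domain $\Delta$ for $u$ very near the side. Between $\Delta$ and the side,
\begin{equation}\label{ladder}
s=u'^{-j}\,(s|_\Delta)\,u^j,\qquad j\ge0.
\end{equation}

\begin{lemma}\label{integer_lemma}
There are a function $h':X\to\Z$ and a constant $C$ such that:
\begin{enumerate}
\item $j/C-C\le h'(x)-h'(E^jx)\le Cj$ whenever $E^jx$ is defined;
\item for $s\in S$, the function $h'\circ s-h'$ is constant on each of finitely
many convex sets covering $X$;
\item for each $D$, the connected subsets of the Schreier graph of $(K,S)$ on $X$
on which $h'$ varies by at most $D$ have bounded cardinality.
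\end{enumerate}
\end{lemma}
\begin{proof}
Subdivide the runs, along finite forward orbits of elements and of cuts, into
finitely many convex pieces, each mapped by $E$ onto a union of pieces. Each root
is a piece. We can make $E$ flat on each piece outside $R$, except for
arbitrarily small pieces around those breaks which have infinite forward orbit.
By Lemma~\ref{forest_lemma}(a), we may assume that these small pieces are not met
by the words $u$, $u'$ and $s|_\Delta$ in \eqref{ladder}, nor by the ancestors of
the finitely many elements of $\Delta$ and $s\Delta$ left out in (a).

Give each piece the weight $\max(h(x)-h(Ex))$, and each root its height. For any
choice of weights, let $h'(x)$ be the total weight of the ancestors of $x$.
Property (2) holds provided that in each case of \eqref{ladder} the $h'$-shifts
of $u$, $u'$ and $s|_\Delta$ are constant, and the first two are equal. These are
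finitely many homogeneous linear equations with integer coefficients, and our
weights satisfy them. Property (1) holds provided that each simple cycle in the
transition graph of the pieces has positive weight. Our weights satisfy this too,
since following a cycle backwards produces infinitely many descendants, whose
heights tend to infinity. Hence there is a rational solution, and so an integral
one.

For (3), partition $X$ into finitely many convex {\em parts} on which all the
functions in (2) are constant. Join $(x,i)$ to $(sx,i+h'(sx)-h'(x))$ whenever
both lie in $X\times\{0,\dots,D\}$. By (1), each component of this graph is
finite. Write a component as $\{(g_jx,i_j)\}$, reading the $g_j$ along a spanning
tree. Let $A$ be the convex set of those $x'$ such that $g_jx'$ lies in the same
part as $g_jx$ for all $j$. The $g_j$ have constant $h'$-shift on $A$, so the
components $\{(g_jx',i_j)\}$ with $x'\in A$ are all isomorphic. For some $j$, the
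set $g_jA$ is an initial segment of a part. Two initial segments of one part
intersect. So the size of the component is determined by this part and by $i_j$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The members of $X$ just to the left of $y\in\Lambda$ lie in a single run. Let
$p(y)\in I$ be the left end of this run, and let $\omega(y)$ be a fixed element
of $K$ extending its band.

(1) As long as $e_n(y)W$ lies in the run of $E^ny$, it moves towards $R$. So
$e_n(y)x\le p(E^ny)$ for some $n$ bounded in terms of $W$. This inequality
persists, since $\omega(y)p(y)\le p(Ey)$ by Lemma~\ref{run_lemma}.

(2) Write $g$ as a product of generators. No word takes the left germ of $y$ to
an exceptional side. So the left germ of each generator in turn is that of a
word.

(3) Write $\tau(g)$ for the value of $h'\circ g-h'$ just to the left of $y$, and
call the sequence $e_n(gy)g$ the {\em ray} of $g$. Along a ray, $\tau$ decreases
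at a linear rate. For $s\in S$, the rays of $g$ and $sg$, regarded as sets of
left germs at $y$, lie within a uniformly bounded distance of each other. If $s$
is a word of bounded length at $gy$, they merge after boundedly many steps.
Otherwise \eqref{ladder} applies, and until they merge they stay near $u^jg$ and
$u'^jsg=su^jg$ respectively.

Suppose that $\tau(g_j)\ge m$ for all $j\le i$, and let $\pi_j$ be the first term
of the ray of $g_j$ with $\tau<m$. Consecutive $\pi_j$ have germs a bounded
distance apart. So for $x\in X$ just to the left of $y$, the elements $\pi_0x$
and $\pi_ix$ are joined by a path on which $h'$ varies by a bounded amount. By
Lemma~\ref{integer_lemma}(3), $\pi_ix\in B_C\pi_0x$ for a uniform $C$. Two PL
maps which agree on members of $X$ accumulating at $y$ from the left have the
same left germ, so $\pi_i\approx_y b\pi_0$ for some $b\in B_C$.

If $\tau(g_i)$ is bounded below, this gives the second alternative. If not, then
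for each $m\le0$ take $i$ as large as possible. Then $g_i$ is a bounded distance
from $\pi_i$, and hence from $\pi_0$. As $m$ varies, the elements $\pi_0$ come
within a bounded distance of every $e_n(y)$. This gives the first alternative.
\end{proof}

\section{Subgroups of $\PL^+(I)$}\label{main_section}

\begin{thmA}
Let $G$ be a subgroup of $\PL^+(I)$. Then either $G$ is elementary amenable, or
$G$ contains a copy of $F$.
\end{thmA}
\begin{proof}
Suppose that neither holds. Apply Lemmas~\ref{chain_lemma} and
\ref{wandering_lemma}, and discard the first four terms of the chain. Then
$K=K_1$ has a wandering interval whose orbit $X$ accumulates from the right at
every $a_k$. Fix $S$, and apply Theorem~B.

Let $\Phi$ be the closure of the $K$-orbit of $c=(c_k)$ in the product of the
discrete sets $Kc_k$. Two points {\em agree to level} $k$ if their first $k$
coordinates are equal. For $\phi\in\Phi$ put $y(\phi)=\sup_k\phi(k)$. This
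function is equivariant and lower semicontinuous. Each interval
$(\phi(k),\phi(k+1))$ equals some $g(c_k,c_{k+1})$, and so contains a member of
$X$. Thus $y(\phi)\in\Lambda$. By Lemma~\ref{chain_lemma}(3),
$$g\approx_{y(\phi)}g'\quad\Longrightarrow\quad g\phi=g'\phi.$$
So the statements about germs in Theorem~B become statements about $\Phi$. Define
$\sigma\phi=\omega(y(\phi))\phi$. By Theorem~B(1),
\begin{equation}\label{separate}
(\sigma^n\phi)(k)\le p(y(\sigma^n\phi))<y(\sigma^n\phi)
\end{equation}
as soon as $n$ exceeds a bound depending only on $\phi(k)$ and $\phi(k+1)$. In
particular the points $\sigma^n\phi$ are distinct. Let $W(\phi)$ be their set of
accumulation points.

A {\em thread} is a relatively compact sequence $\phi_0,\phi_1,\dots$ in $\Phi$
such that $\phi_{i+1}\in S\phi_i$ and no point occurs infinitely often. Its
{\em limit set} is its set of accumulation points. Let $\Theta$ be the
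$K$-invariant set of initial points of threads. By K\"onig's lemma, an infinite
relatively compact set which is connected by generators contains a thread from
each of its points.

\step{1} {\em Threads exist.}

Choose generators for each $K_k$, and express them as words in the generators of
$K_{k-1}$. Let $g_k\in K_k$ move $c_{k+1}$, and expand it successively into a word
in $S$. Consider the union of the paths from $c$ spelled by these words. It is
infinite, since the points $g_kc$ are distinct. Its $j$th coordinates form a
finite set, since for $k\ge j$ the word for $g_k$ is a concatenation of words for
generators of $K_j$, which fix $c_j$.

\step{2} {\em The limit set $\Omega$ of a thread contains a thread from each of
its points $\psi$.}

Otherwise the set $\Psi$ of points joined to $\psi$ by paths in $\Omega$ is
finite. Choose $k$ so that level $k$ distinguishes the points of $\Psi$ from each
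other, and those of $S\Psi\setminus\Psi$ from all points of $\Omega$. From some
time $i_0$ on, $\phi_i$ agrees to level $k$ with a path $\psi_i$ in $\Psi$ which
uses the same generators. At suitable later times $\phi_i$ agrees with
$\psi_i=\psi$ to arbitrarily high level. Hence $\phi_{i_0}=\psi_{i_0}$, and the
thread stays in $\Psi$, which is absurd.

\step{3} {\em For every thread, with limit set $\Omega$, each $\sigma^n\phi_0$
lies in some $B_C\phi_i$. Hence $W(\phi_0)$ is a nonempty compact subset of
$B_C\Omega$.}

If not, Theorem~B(3) gives $n_i$ such that the points $\sigma^{n_i}\phi_i$ form a
finite set. Choose $k$ so that $\psi(k)>p(y(\psi))$ for all $\psi$ in this set.
By \eqref{separate} and relative compactness, the $n_i$ are bounded. So there are
only finitely many $\phi_i$, a contradiction.

Let $\phi\in\Theta$. Then $y(\phi)$ is not eventually periodic. For otherwise the
sequence $\sigma^n\phi$ would contain an infinite forward orbit of a single
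element, and some coordinate would take infinitely many values. By Theorem~B(2),
the $\sigma$-orbits of $\phi$ and $g\phi$ eventually coincide, and so
$W(g\phi)=W(\phi)$.

Interpolating the sequence $\sigma^n\phi$ gives a thread whose limit set contains
$W(\phi)$ and lies in $B_CW(\phi)$. By Steps~2 and~3, $W(\phi)\subset\Theta$ and
\begin{equation}\label{invariant}
\sigma^n\psi\in B_{2C}W(\phi)\quad\text{for all $\psi\in W(\phi)$ and $n\ge0$.}
\end{equation}

\step{4} {\em There is a nonempty compact set $W\subset\Phi$ such that:
\begin{enumerate}
\item[(a)] each $\psi\in W$ is a limit of points $f\in B_{2C}W$ satisfying
$y(\psi)\le p<y(f)$, for a single $p\in P$;
\item[(b)] if a thread starts in $KW$ and has limit set $\Omega$, then
$W\subset B_{3C}\Omega$.
\end{enumerate}}

Consider the nonempty compact sets $Z\subset\Theta$ with $W(\psi)\subset Z$ for
all $\psi\in Z$. For $\phi\in\Theta$, let $Z(\phi)$ be the closure of the union
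of the sets $W(\psi)$ with $\psi\in W(\phi)$. By \eqref{invariant} it lies in
$B_{2C}W(\phi)$, and therefore belongs to this family. By Zorn's lemma there is a
minimal member $Z$. For every $\phi\in Z$ we have
$Z=Z(\phi)\subset B_{2C}W(\phi)$.

Fix $\phi\in Z$, and put $W=W(\phi)$. Then (b) follows from Step~3. Since
$\phi\in KW$, \eqref{invariant} shows that $\sigma^n\phi\in B_{2C}W$ for large
$n$. So (a) follows from \eqref{separate}.

\step{5} Call a closed subset $Q\subset W$ {\em $D$-dense} if $W\subset B_DQ$.
{\em If $Q$ is $D$-dense for some $D$, then it is $D_0$-dense, where
$D_0=8C+2$.}

Start with any $q_1\in Q$ and $k_1=1$. Given $q_i$ and $k_i$, use (a) to find
$f_i\in B_{2C}W$ which agrees with $q_i$ to level $k_i$, together with $p_i\in P$
and $k_{i+1}>k_i$ such that
$$f_i(k_i)\le p_i<f_i(k_{i+1}).$$
Choose $b_i\in B_{2C+D}$ with $q_{i+1}=b_if_i\in Q$. The limits
$$\phi_i=\lim_{j\to\infty}(b_{j-1}\cdots b_i)^{-1}q_j$$
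exist. They satisfy $\phi_{i+1}=b_i\phi_i$, and $\phi_i$ agrees with $f_i$ to
level $k_{i+1}$. So the sequence $\phi_i$ is relatively compact and accumulates
only in $Q$. By the inequalities above, no point occurs in it more than $|P|$
times.

Interpolate to get a thread. Each of its points is within $C+D/2+1$ of some
$\phi_i$, so its limit set lies in $B_{C+D/2+1}Q$. By Step~2 this limit set
contains a thread, to which (b) applies. Hence $Q$ is $(4C+D/2+1)$-dense, and the
least possible $D$ is at most $D_0$.

\step{6} For $\psi\in\Phi$, let $\nu(\psi)$ be the number of points of the finite
set $B_{2C+D_0}P$ which are less than $y(\psi)$. The sets
$Q_r=\{\psi\in W:\nu(\psi)\le r\}$ are closed. Let $r\ge0$ be least such that
$Q_r$ is $D$-dense for some $D$. By Step~5 it is $D_0$-dense.

Given $\psi\in W$, take $f_i\to\psi$ and $p$ as in (a). After passing to a
subsequence, there is a single $b\in B_{2C+D_0}$ with $bf_i\in Q_r$ for all $i$.
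Then $b\psi\in W$ and
$$y(b\psi)\le bp<y(bf_i),$$
so $\nu(b\psi)<r$. Thus $Q_{r-1}$ is $(2C+D_0)$-dense. This contradicts the
choice of $r$, and proves the theorem.
\end{proof}

\begin{corollary}\label{amenable_corollary}
For a subgroup of $\PL^+(I)$, the following are equivalent: it is amenable; it is
elementary amenable; it contains no copy of $F$. A subgroup of $\PL^+(S^1)$ is
amenable if and only if it is elementary amenable, if and only if it contains
neither $F$ nor a nonabelian free group.
\end{corollary}
\begin{proof}
The first statement follows from Theorem~A and Theorem~\ref{OpenAI_theorem}. By
Margulis \cite{Margulis}, a group of circle homeomorphisms without nonabelian
free subgroups preserves a probability measure. Rotation number is then a
homomorphism, whose kernel fixes a point. So the second statement follows from
the first.
\end{proof}

\begin{remark}
Several steps adapt known ideas. Bounding distortion along pairwise disjoint
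intervals, as in Lemma~\ref{walk_lemma}, goes back to Denjoy; compare
Martens--Tresser \cite{Martens_Tresser} for piecewise affine maps.
Lemma~\ref{run_lemma} is analogous to the ping-pong partitions of
Deroin--Kleptsyn--Navas \cite{DKN} for free groups of analytic diffeomorphisms.
Systems of bands come from the Rips theory of pseudogroups, and
Lemma~\ref{integer_lemma}(3) is a form of Imanishi's argument on families of
finite orbits; see \cite{GLP}. The rewriting in Lemma~\ref{forest_lemma} is
Stallings folding \cite{Stallings}.
\end{remark}

\end{document}
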